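\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newtheorem*{ThmD}{Theorem D}
\newtheorem*{ThmLaurent}{Laurent Theorem}
\newtheorem*{ThmJMP}{Jordan--Malcev--Platonov Theorem}
\newtheorem*{ThmShankar}{Shankar Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Remark}[Lemma]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\td}{td}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\cF}{{\mathcal F}}
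\newcommand{\cT}{{\mathcal T}}
\newcommand{\step}[1]{\medskip\noindent{\bfseries\itshape #1}}

\begin{document}

\title{Braids and simple loops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
T.~Koberda and R.~Santharoubane constructed linear representations of surface
groups that have infinite image although every simple loop has finite order.
We show that in a given rank $r$ this can happen only in bounded genus. It
follows that the Grothendieck--Katz $p$-curvature conjecture holds for
connections of rank $r$ on generic curves of sufficiently large genus. We prove
also that a strongly irreducible representation of rank $r$ of a sphere with
holes, whose conjugacy class has a finite braid orbit, has a bounded number of
non-scalar boundary monodromies. This extends the qualitative part of Tykhyy's
conjecture from rank two to all ranks.
\end{abstract}

\maketitle

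\section{Introduction}

This paper is about two questions on a representation
$\rho\colon\pi_1(\Sigma)\to\GL_r(\C)$ of the fundamental group of a surface.

The first one was raised by M.~Kisin and C.~McMullen (see \cite{KS}). Suppose
that $\rho$ has finite order on every simple loop. Must its image be finite?
By a theorem of A.~Shankar, a positive answer for a given surface and a given
rank implies the Grothendieck--Katz $p$-curvature conjecture \cite{Ka} in that
rank on the corresponding generic curve.

The second question asks when the conjugacy class of $\rho$ has a finite orbit
under the mapping class group. If $\Sigma$ is a sphere with holes, then $\rho$
is a tuple of matrices, the acting group is a braid group, and finite orbits
correspond to algebraic solutions of the Schlesinger equations. See \cite{Litt}
for a survey.

Both questions are well understood in rank two. In higher rank the answer to the
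first one is negative in general, and no classification is known for the second.
I show that, once the rank is fixed, the exceptional representations have bounded
topological complexity. The proofs loosely resemble a scheme that V.~Lin \cite{Lin} devised
for representations of braids by permutations.

\subsection{Notation and some definitions}

\begin{Definition}\label{Def: main}
{\bf a)} {\itshape Surfaces.} Throughout, $\Sigma$ is a compact connected
oriented surface of genus $g$ with $n\ge0$ boundary components, $*$ is an
interior point, and $\pi=\pi_1(\Sigma,*)$. A {\em simple loop} is an embedded
closed curve through $*$. It may be contractible or parallel to the boundary.
A {\em standard system} is a usual geometric system of generators
$a_1,b_1,\dots,a_g,b_g,d_1,\dots,d_n$ of $\pi$. The pairs $a_i,b_i$ are its
{\em handles} and the $d_j$ are its {\em boundary loops}.

\smallskip
{\bf b)} {\itshape Fans.} A {\em fan} of length $m$ is a sequence
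$(\gamma_1,\dots,\gamma_m)$ of oriented simple loops that meet only at $*$ and
whose ends occur around $*$ in the following positive cyclic order: the beginning
of $\gamma_1$, the end of $\gamma_1$, the beginning of $\gamma_2$, the end of
$\gamma_2$, and so on. We identify a fan with the tuple of the homotopy classes
of its loops. Suitably oriented, the boundary loops form a fan, and so do $g$
loops chosen one from each handle.

\smallskip
{\bf c)} {\itshape The semisimple part.} For $\rho\colon\pi\to\GL_r(\C)$ let
$\mathbf G$ be the Zariski closure of $\rho(\pi)$. We denote by $\g_\rho$ the
quotient of the Lie algebra of $\mathbf G$ by its solvable radical. The group
$\pi$ acts on $\g_\rho$ by conjugation, and $\g_\rho=0$ if and only if
$\rho(\pi)$ is virtually solvable. We call $\rho$ {\em strongly irreducible} if
its restriction to every subgroup of finite index is irreducible.\smallskip
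{\bf d)} {\itshape Basic groups.} Let $\g\ne0$ be a semisimple complex Lie
algebra. A group $G$ with $\Inn\g\subseteq G\subseteq\Aut\g$ is {\em basic} if it
permutes the simple ideals of $\g$ transitively. It is an algebraic group with
identity component $G^0=\Inn\g$. Up to isomorphism there are finitely many basic
groups of each dimension.

\smallskip
{\bf e)} {\itshape Two conditions.} A matrix is {\em quasi-unipotent} if its
eigenvalues are roots of unity. We consider the following conditions on $\rho$:
\begin{itemize}
\item[(U)] the image of every simple loop is quasi-unipotent;
\item[(T)] every Dehn twist has a positive power that fixes the conjugacy class
of $\rho$.
\end{itemize}
Condition (T) holds whenever the conjugacy class of $\rho$ has a finite orbit
under the mapping class group or, for $g=0$, under the braid group.
\end{Definition}

\subsection{Simple loops of finite order}
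A.~Patel, A.~Shankar and J.~P.~Whang \cite{PSW} proved that in positive genus a
semisimple representation of rank two which has finite order on simple loops has
finite image. They also proved the $p$-curvature conjecture in rank two on
generic curves. T.~Koberda and R.~Santharoubane \cite{KS} showed that in every
genus $g\ge2$ there is a representation of some higher rank which has finite
order on simple loops and infinite image. Further examples are due to
J.~Malestein and A.~Putman \cite{MP}. I know of no earlier positive answer in any
rank $r\ge3$.

\subsection{Finite orbits}
In rank two and positive genus the finite orbits were classified in \cite{BGMW}.
For spheres they were classified by O.~Lisovyy and Yu.~Tykhyy \cite{LT} in the
case of four holes, and in general by the combined work of Y.~H.~J.~Lam,
A.~Landesman and D.~Litt \cite{LLL} and of S.~Bronstein and A.~Maret \cite{BM}.
The outcome confirms a conjecture of Tykhyy. In particular, a Zariski dense
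representation into $\SL_2(\C)$ with a finite braid orbit has at most six
non-scalar boundary monodromies.

In arbitrary rank the principal result is the theorem of Landesman and Litt
\cite{LL}: a representation with a finite orbit has finite image if
$r<\sqrt{g+1}$. Its proof uses Hodge theory, and it gives no information when
$g=0$. Related results for $\Aut F_n$ and compact groups are in \cite{CDM}.

\subsection{Three quoted theorems}
A {\em torsion coset} in $(\C^*)^N$ is a translate of a subtorus by a point of
finite order.

\begin{ThmLaurent}[\cite{La}]
The Zariski closure of any set of points of finite order in $(\C^*)^N$ is a
finite union of torsion cosets.
\end{ThmLaurent}

\begin{ThmJMP}[see {\cite[Chapters 3, 9, 10]{We}}]
There is a number $J(r)$ such that every virtually solvable subgroup of
$\GL_r(\C)$ has a normal subgroup of index at most $J(r)$ which is conjugate to a
group of triangular matrices.
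\end{ThmJMP}

A smooth complex curve of genus $g$ with $n$ punctures is {\em generic} if its
moduli point lies in no proper closed subvariety of $\mathcal M_{g,n}$ defined
over $\overline\Q$. The $p$-curvature conjecture predicts that an algebraic
connection has finite monodromy if, after spreading out, its $p$-curvature
vanishes for almost all primes $p$.

\begin{ThmShankar}[\cite{Sh}]
If an algebraic connection on a generic curve has vanishing $p$-curvature for
almost all $p$, then its monodromy along every simple loop has finite order.
\end{ThmShankar}

The last theorem is needed only for Theorem B.

\subsection{Main results}
For every $r\ge1$ there is a number $N(r)$, depending on nothing else, for which
Theorems A, B and C hold.

\begin{ThmA}
Let $g\ge N(r)$ and let $\rho\colon\pi\to\GL_r(\C)$ be a representation.

$a)$ If the image of every simple loop is quasi-unipotent, then $\rho(\pi)$ has a
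unipotent subgroup of finite index.

$b)$ If the image of every simple loop has finite order, then $\rho(\pi)$ is
finite.
\end{ThmA}

\begin{ThmB}
The $p$-curvature conjecture holds for connections of rank $r$ on generic curves
of genus $g\ge N(r)$.
\end{ThmB}

The next theorem applies in every genus. Its main case is that of a finite braid
orbit, with $g=0$.

\begin{ThmC}
Let $\rho\colon\pi\to\GL_r(\C)$ satisfy {\rm(U)} or {\rm(T)}.

$a)$ Fewer than $N(r)$ boundary loops act non-trivially on $\g_\rho$.

$b)$ If $\rho$ is strongly irreducible, then fewer than $N(r)$ boundary loops
have non-scalar image.

$c)$ If $g\ge N(r)$, then $\g_\rho=0$.
\end{ThmC}

All three rest on the following statement, which involves no arithmetic.

\begin{ThmD}
Let $G$ be a basic group and let $W$ be a proper Zariski closed subset of
$(G^0)^m$. There is a number $N(G,W)$, independent of $\Sigma$, with the
following property. Suppose that $\rho\colon\pi\to G$ has Zariski dense image and
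that some fan of length $N(G,W)$ has no entry in $\Ker\rho$. Then there is a fan
$(\gamma_1,\dots,\gamma_m)$ such that
$$(\rho(\gamma_1),\dots,\rho(\gamma_m))\in(G^0)^m\setminus W.$$
\end{ThmD}

\begin{Remark}
The dependence on $r$ cannot be removed. For Theorem A this follows from
\cite{KS}. For Theorem C it follows from the rigid local systems of Jordan and
Pochhammer, which have rank $r$ and $r+1$ non-scalar local monodromies.

The proof gives no explicit value of $N(r)$. For finite orbits, Theorem C$(c)$ is
therefore weaker than the theorem of \cite{LL}, and the case $r=2$ of Theorem
C$(b)$ is weaker than the classification quoted above.
\end{Remark}

\subsection{Strategy and location of proofs}
To classify homomorphisms $\psi\colon B_k\to\mathbf S(n)$, Lin
\cite[Sections 5--7]{Lin} sets aside the first two strings. The braid group of
the other strings acts on each {\em component} of $\psi(\sigma_1)$, that is, on
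each family of cycles of equal length. This smaller action, the {\em retraction},
is easier to recognize than $\psi$. He treats long and short components
separately, and he obtains contradictions by comparing the retractions taken at
the two ends of the braid. His theorems require $n\le2k$, while our orbits have
no a priori bound, so none of them can be quoted here. Our argument loosely resembles his
scheme, with transcendence degree in place of cardinality.

\step{Long components.} Assuming Theorem D false, we pass to an ultraproduct of
counterexamples. This gives a family of arbitrarily long tuples which is
preserved by braids. A component is now a set of equal entries. If the tuples
took a bounded number of values, then the values on the long components would
form a finite set invariant under conjugation, which is impossible
(Lemma \ref{Lm: long components}).

\step{Retraction.} We freeze a bounded number of entries and adjoin their
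coordinates to the ground field. Over the new field a long stretch of the other
entries consists of independent generic points of varieties of one and the same
dimension. Each of these varieties is a coset, and its left and right stabilizers
turn out to be the same group $H$ (Lemma \ref{Lm: retraction}). Thus the braids
of the remaining strings act, modulo $H$, on tuples of elements of $N_G(H)/H$.

\step{The two ends.} We conjugate one end of the tuple by a loop and braid it
into the other end. Unless the loop normalizes $H$, this produces tuples of
larger dimension. Hence $H=G^0$ (Lemma \ref{Lm: two ends}), and Theorem D
follows.

\step{Torsion points and solvable groups.} By Laurent Theorem, conditions (U) and
(T) confine all fans to a proper closed subset. This gives Theorem C. What remains
of Theorem A is the virtually solvable case, which is handled by sliding handles
(Section \ref{sec: applications}).

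\medskip
Several ingredients are not mine. Extracting an independent sequence over a
bounded set of parameters is a standard device of stability theory. Ultraproducts
and stabilizers of varieties are used in a similar way in the theory of
approximate groups \cite{Hr,BGT}. Relations among roots of unity were applied to
finite braid orbits in \cite{DM,LT}. Lemmas \ref{Lm: slide} and
\ref{Lm: trivial handle} are versions of arguments of N.~Dunfield and
W.~Thurston \cite[Section 6]{DT}.

\section{Auxiliary results}

This section collects elementary facts about loops, algebraic groups and roots of
unity. They are independent of Section \ref{sec: retractions}.

\subsection{Fans}
A fan of length $m$ lies in a subsurface $P\subset\Sigma$ homeomorphic to a disc
with $m$ holes. We may take $*$ on the outer boundary of $P$. The loops of the fan
are then the usual free generators of $\pi_1(P)$, and their product is the outer
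boundary.

\begin{Lemma}\label{Lm: operations}
Each of the following operations turns a fan into a fan:

$a)$ deleting an entry;

$b)$ fusing two adjacent entries $x,y$ into the single entry $xy$;

$c)$ replacing two adjacent entries $(x,y)$ by $(xyx^{-1},x)$ or by
$(y,y^{-1}xy)$.
\end{Lemma}

\begin{proof}
Part $(a)$ is clear. In $(b)$ the end of $x$ is adjacent to the beginning of $y$,
so the junction of the two loops can be pushed off $*$. The braid moves $(c)$ are
induced by homeomorphisms of $P$ that exchange two holes and fix the outer
boundary. Such a homeomorphism takes fans in $P$ to fans in $P$, whether or not it
extends to $\Sigma$.
\end{proof}

Let $X$ and $Y$ be adjacent segments of a tuple, and let $p$ be the product of the
entries of $X$. Repeating the first move of $(c)$ gives the move
\begin{equation}\label{eq: block move}
(X,Y)\longmapsto(pYp^{-1},X),
\end{equation}
where $Y$ is conjugated entry by entry.

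\begin{Lemma}\label{Lm: generators}
Let $(\gamma_1,\dots,\gamma_m)$ be a fan, $m\ge3$. Then $\pi$ is generated by the
elements $\beta$ for which $(\beta,\gamma_p,\gamma_{p+1},\dots,\gamma_q)$ is a fan
for some $p,q$ with $q-p+1\ge(m-2)/3$.
\end{Lemma}

\begin{proof}
Cut $\Sigma$ along all the $\gamma_i$. The pieces are compact surfaces with
corners, the corners being copies of $*$. Given a loop at $*$, slide its crossings
with the $\gamma_i$ to $*$. The loop becomes a product of paths, each of which
joins two corners of one piece. Such a path is homotopic to a product of embedded
arcs that join corners through the interior of the piece. Hence $\pi$ is generated
by simple loops $\beta$ that meet the $\gamma_i$ only at $*$.

The two ends of such a $\beta$ fall between the beginning and the end of at most
two of the $\gamma_i$. They divide the remaining indices into at most three
intervals. Keep the longest interval $[p,q]$. Once the other $\gamma_i$ are
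erased, the two ends of $\beta$ are adjacent, and they lie between the end of
$\gamma_q$ and the beginning of $\gamma_p$. So
$(\beta^{\pm1},\gamma_p,\dots,\gamma_q)$ is a fan for one choice of the sign.
\end{proof}

\subsection{Handles}

\begin{Lemma}\label{Lm: slide}
Let $f$ be a homomorphism from $\pi$ to any group. Suppose that
$f(a_1)=f(b_1)=1$ for some standard system, and let $x\in f(\pi)$. Then there is
another standard system whose first loop has image $x$ and whose other loops have
the same images as before.
\end{Lemma}

\begin{proof}
Cut $\Sigma$ along a curve parallel to $b_1$ and fill the two holes with discs
$D,D'$. Call the result $\widehat\Sigma$. The quotient of $\pi$ by the normal
closure of $b_1$ is the free product $\pi_1(\widehat\Sigma)*\langle a_1\rangle$.
Here $a_1$ runs from $*$ to $D$ and returns from $D'$, and the generators outside
the first handle lie in $\pi_1(\widehat\Sigma)$. The homomorphism $f$ factors
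through this quotient, and $x=f(\xi)$ for some $\xi\in\pi_1(\widehat\Sigma)$.

Drag $D$ along a closed path in $\widehat\Sigma$ that avoids $*$ and $D'$. This
gives a homeomorphism of $\widehat\Sigma$ fixing $D$, $D'$ and $*$, and hence a
homeomorphism $\varphi$ of $\Sigma$ that preserves the conjugacy class of $b_1$.
On the quotient, $\varphi$ fixes $\pi_1(\widehat\Sigma)$ and, for a suitable path,
takes $a_1$ to $\xi a_1$. Apply $\varphi$ to the given system.
\end{proof}

\begin{Lemma}\label{Lm: genus gives fan}
If $f$ is a non-trivial homomorphism from $\pi$ to any group, then some fan of
length $g$ has no entry in $\Ker f$.
\end{Lemma}

\begin{proof}
By Lemma \ref{Lm: slide}, which applies equally to any handle, we can remove the
handles lying in $\Ker f$ one at a time. Then choose from each handle a loop
outside $\Ker f$.
\end{proof}

\begin{Lemma}\label{Lm: trivial handle}
Let $S$ be a surface of genus $h$ with one boundary component.

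$a)$ If $f$ maps $\pi_1(S)$ to a group of order at most $J$ and $h\ge J^2$, then
$S$ contains a one-holed torus all of whose loops lie in $\Ker f$.

$b)$ If $f\colon\pi_1(S)\to\C^*$ has finite image and $h\ge2$, then $S$ contains a
subsurface of genus $h-1$ with one boundary component all of whose loops lie in
$\Ker f$.
\end{Lemma}

\begin{proof}
$a)$ Take $J$ handles of a standard system, oriented so that $(a_1,\dots,a_J)$ is
a fan. Two of the $J+1$ products $1,\ a_1,\ a_1a_2,\ \dots,\ a_1\cdots a_J$ have
the same image, so some $a_p\cdots a_q$ lies in $\Ker f$. This is a simple loop
that crosses a curve parallel to $b_p$ exactly once.

Do this in $J$ disjoint subsurfaces of genus $J$. We obtain $J$ disjoint one-holed
tori, each containing a non-separating curve from $\Ker f$. Choose a standard
system in which these tori carry the first $J$ handles and the curves just found
are $b_1,\dots,b_J$. Repeating the argument, we get a simple loop
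$a_p\cdots a_q\in\Ker f$ that crosses $b_p\in\Ker f$ once. A neighborhood of these
two curves is the required torus.

$b)$ The image of $f$ is cyclic, so $f$ factors through a homomorphism
$H_1(S;\Z)\to\Z$. The latter is a multiple of the intersection number with a
primitive class. Such a class is represented by a non-separating simple closed
curve \cite[Chapter 6]{FM}. Take a subsurface of genus $h-1$ disjoint from this
curve.
\end{proof}

\subsection{Two lemmas on algebraic groups}

\begin{Lemma}\label{Lm: basic}
Let $G\subseteq\Aut\g$ be a basic group and $\Gamma\subset G$ a Zariski dense
subgroup.

$a)$ The only $\Gamma$-invariant subspaces of $\g$ are $0$ and $\g$.

$b)$ A finite subset of $G$ normalized by $\Gamma$ is contained in $\{1\}$.

$c)$ There is a non-empty Zariski open set $\mathcal O\subset G^0\times G^0$ such
that every pair in $\mathcal O$ has trivial centralizer in $\Aut\g$.
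\end{Lemma}

\begin{proof}
A $\Gamma$-invariant subspace is $G$-invariant. It is therefore an ideal, and
$(a)$ follows from the transitivity of $G$ on the simple ideals.

An automorphism of $\g$ that commutes with $G^0=\Inn\g$ is the identity. A finite
set normalized by $\Gamma$ is normalized by $G$, so it is centralized by the
connected group $G^0$. This proves $(b)$.

For $(c)$, let $\mathcal O$ consist of the pairs that generate the same
associative subalgebra of $\operatorname{End}\g$ as the whole of $G^0$. This
condition is open. It is satisfied by some pair, because a connected semisimple
group has a dense subgroup with two generators \cite{Ku}. An automorphism
commuting with such a pair commutes with $G^0$.
\end{proof}

\begin{Lemma}\label{Lm: cosets}
Let $Z,Z'$ be irreducible closed subsets of dimension $e$ in an algebraic group
over an algebraically closed field. Then $\dim\overline{ZZ'}\ge e$. If equality
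holds, then there is a connected closed subgroup $H$ such that $Z=zH$ and $Z'=Hz'$
for all $z\in Z$, $z'\in Z'$. In particular, $H=Z^{-1}Z=Z'Z'^{-1}$.
\end{Lemma}

\begin{proof}
The irreducible set $\overline{ZZ'}$ contains every translate $Zz'$, $z'\in Z'$.
If its dimension is $e$, then all these translates coincide. The closed subgroup
$R=\{x\mid Zx=Z\}$ then satisfies $Z'z'^{-1}\subseteq R$ and $zR\subseteq Z$.
Hence $\dim R=e$, and we may take $H=R^0$.
\end{proof}

\subsection{Roots of unity}
For a triple $y=(y_1,y_2,y_3)$ of elements of a group and for $j\ge1$, put
\begin{equation}\label{eq: cj}
c_j(y)=(y_1y_2)^j\,y_2\,(y_1y_2)^{-j}\,y_3.
\end{equation}

\begin{Lemma}\label{Lm: torsion}
Let $G\subseteq\Aut\g$ be a basic group, and let $\cT\subset(G^0)^3$ be the set of
triples $y$ for which all $c_j(y)$ are quasi-unipotent on $\g$. Then $\cT$ is not
Zariski dense in $(G^0)^3$.
\end{Lemma}

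\begin{proof}
Suppose that it is dense. Put $d=\dim\g$ and $L=3d+1$. Let $\mathcal P$ be the
variety of $L$-tuples of monic polynomials of degree $d$ with non-zero constant
terms. Let $\chi\colon(G^0)^3\to\mathcal P$ assign to $y$ the characteristic
polynomials of $c_1(y),\dots,c_L(y)$. The closure $Y$ of the image of $\chi$ has
dimension at most $3d$.

Let $\omega\colon(\C^*)^{dL}\to\mathcal P$ be the finite map that takes roots to
polynomials, and let $X$ be the closure of the set of points of finite order in
$\omega^{-1}(Y)$. By Laurent Theorem, $X$ is a finite union of torsion cosets,
each of dimension at most $3d$. The set $\omega(X)$ is closed and contains
$\chi(\cT)$, so it contains the whole image of $\chi$. The coordinates of a point
of a torsion coset of dimension $\delta$ generate a group of rank at most
$\delta$. We conclude:
\begin{itemize}
\item[$(*)$] for every $y\in(G^0)^3$, the eigenvalues of $c_1(y),\dots,c_L(y)$
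generate a subgroup of $\C^*$ of rank at most $3d$.
\end{itemize}

Now let $s\in\C$ be transcendental, and define a triple $y$ in $\SL_2(\C)$ by
$$
y_1y_2=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
y_2=\begin{pmatrix}1&0\\s&1\end{pmatrix},\qquad
y_3=\begin{pmatrix}1&0\\-1&1\end{pmatrix}.
$$
The trace of $c_j(y)$ is $2+j^2s$. Its eigenvalues $\lambda_j^{\pm1}$ are
therefore transcendental, and they generate the extension of $\Q(s)$ by a square
root of $s(j^2s+4)$. The elements $s(j^2s+4)$, $1\le j\le L$, are independent
modulo squares in $\Q(s)^*$. So for each $j$ there is an automorphism of
$\Q(s,\lambda_1,\dots,\lambda_L)$ that inverts $\lambda_j$ and fixes the other
$\lambda_i$. Applying it to a relation $\prod\lambda_i^{n_i}=1$ gives
$\lambda_j^{2n_j}=1$, whence $n_j=0$. Thus $\lambda_1,\dots,\lambda_L$ are
multiplicatively independent.

Choose a subalgebra $\mathfrak{sl}_2\subseteq\g$ and map $y$ to $(G^0)^3$ by the
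corresponding homomorphism $\SL_2(\C)\to G^0$. The image of $c_j(y)$ has the
eigenvalue $\lambda_j^2$. Since $L>3d$, this contradicts $(*)$.
\end{proof}

\section{Components and retractions of long fans}\label{sec: retractions}

Here we prove Theorem D. Suppose that it fails for some $G$ and
$W\subset(G^0)^m$. Then for every $\nu\in\mathbb N$ there are a surface
$\Sigma_\nu$ and a homomorphism $\rho_\nu\colon\pi_1(\Sigma_\nu)\to G$ with
Zariski dense image such that
\begin{itemize}
\item[$(i)$] some fan of length $\nu$ has no entry in $\Ker\rho_\nu$;
\item[$(ii)$] no fan is mapped by $\rho_\nu$ into $(G^0)^m\setminus W$.
\end{itemize}

\subsection{The limit family}
Fix a non-principal ultrafilter on $\mathbb N$. The words ``almost all $\nu$''
refer to it. Let $K$ be the corresponding ultrapower of $\C$, which is an
algebraically closed field. A point of $G(K)$ is represented by a sequence of
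points of $G(\C)$. Likewise, a finite subset of $G(K)$ or a subspace of
$\g\otimes K$ is represented by a sequence of subsets or subspaces of the same
cardinality or dimension.

Choose a countable algebraically closed field $k\subset\C\subset K$ over which
$G$, its components and $W$ are defined. For a subfield $F\supseteq k$ of $K$ and
a tuple $x$ of points of $G(K)$, we write $F(x)$ for the field generated by their
coordinates and $\td(x/F)$ for its transcendence degree over $F$.

Let $\cF$ be the set of all finite tuples of points of $G(K)$ that are
represented, for almost all $\nu$, by the $\rho_\nu$-image of a fan in
$\Sigma_\nu$. By Lemma \ref{Lm: operations}, the family $\cF$ is closed under
deletion, fusion and braid moves. We use this without further comment. By $(i)$,
it contains arbitrarily long tuples with no entry equal to $1$.

\begin{Lemma}\label{Lm: moving}
Let $(y_1,\dots,y_l)\in\cF$, $l\ge3$. Let $S$ be either a non-empty finite subset
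of $G(K)\setminus\{1\}$ or a non-zero proper subspace of $\g\otimes K$. Then there
are $b\in G(K)$ and $p,q$ with $q-p+1\ge(l-2)/3$ such that
$$(b,y_p,\dots,y_q)\in\cF\qquad\text{and}\qquad bSb^{-1}\ne S.$$
\end{Lemma}

\begin{proof}
Represent $S$ by a sequence $S_\nu$, and the tuple by a sequence of fans. By Lemma
\ref{Lm: basic}$(a,b)$, for almost all $\nu$ the image of $\rho_\nu$ does not
preserve $S_\nu$. So one of the generators $\beta_\nu$ supplied by Lemma
\ref{Lm: generators} does not preserve it. There are finitely many possible
intervals $[p,q]$, so one of them occurs for almost all $\nu$. Let $b$ be the
class of the sequence $\rho_\nu(\beta_\nu)$.
\end{proof}

\subsection{Long components}
A {\em component} of a tuple is the set of all positions occupied by one and the
same element $v\ne1$. Its {\em length} is the number of these positions.

\begin{Lemma}\label{Lm: long components}
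The number of distinct entries of a tuple in $\cF$ is unbounded.
\end{Lemma}

\begin{proof}
Suppose that it never exceeds $M$. Let $s$ be the largest integer such that, for
every $l$, some tuple in $\cF$ has $s$ components of length at least $l$. By the
pigeonhole principle $1\le s\le M$. Fix $l_0$ such that no tuple in $\cF$ has
$s+1$ components of length at least $l_0$. Put $o=M!$ and $L=6l_0+5$, and choose
$$t\ge\max\{Lo,\ (M+1)(M+2)/2\}.$$

Take a tuple with $s$ components of length at least $st$, and let $S$ be the set
of their values. Read the tuple from left to right until one element of $S$ has
occurred $t$ times. Keep these $t$ entries, delete everything else read so far,
and continue with the other elements of $S$. We obtain a tuple in $\cF$ consisting
of $s$ consecutive runs of length $t$, with values $v_1,\dots,v_s$, where
$S=\{v_1,\dots,v_s\}$.

Fusion inside the $i$th run gives $(v_i,v_i^2,\dots,v_i^{M+1})\in\cF$. Two of
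these entries coincide, so $v_i^o=1$. A segment of $o$ copies of $v_i$ thus has
product $1$. By \eqref{eq: block move}, such segments can be permuted without
changing any entry. Let $w$ be the tuple made of $o$ copies of $v_1$, then $o$
copies of $v_2$, and so on up to $v_s$. Writing $w^{(j)}$ for $w$ repeated $j$
times, we get $w^{(L)}\in\cF$.

Apply Lemma \ref{Lm: moving} to $w^{(L)}$ and $S$. The resulting interval has
length at least $(Lso-2)/3\ge(2l_0+1)so$, so it contains $w^{(2l_0)}$. Hence
$(b,w^{(2l_0)})\in\cF$ for some $b$ with $bSb^{-1}\ne S$. By
\eqref{eq: block move},
$$\bigl(b\,w^{(l_0)}b^{-1},\ b,\ w^{(l_0)}\bigr)\in\cF.$$
Each element of $S\cup bSb^{-1}$ occurs here at least $l_0$ times. There are more
than $s$ such elements and none of them is $1$. This contradicts the choice of
$l_0$.
\end{proof}

\subsection{Retraction}
Call a tuple $(y_1,\dots,y_l)$ {\em $e$-free} if
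$$\td\bigl(y_j/k(y_1,\dots,y_{j-1})\bigr)\ge e\qquad\text{for all }j.$$
It is enough to verify this with any larger field in place of
$k(y_1,\dots,y_{j-1})$.

\begin{Lemma}\label{Lm: 1-free}
The family $\cF$ contains $1$-free tuples of every length.
\end{Lemma}

\begin{proof}
Let $l_\nu\le\nu$ be the largest length of a fan in $\Sigma_\nu$ whose entries
have pairwise distinct images. By Lemma \ref{Lm: long components},
$l_\nu\to\infty$ along the ultrafilter. Given $l$, cut such a fan into $l$
consecutive parts, each of length at least $\lfloor l_\nu/l\rfloor$. Let
$A_j\subset G(K)$ be the ultraproduct of the images of the $j$th parts. Then
$A_1\times\dots\times A_l\subset\cF$.

Each $A_j$ is uncountable, being an ultraproduct of finite sets whose sizes tend
to infinity. Only countably many points of $G(K)$ are algebraic over a given
countable field. So we can choose successively $y_j\in A_j$ not algebraic over
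$k(y_1,\dots,y_{j-1})$.
\end{proof}

From now on, {\em $e$ is the largest integer such that $\cF$ contains $e$-free
tuples of every length}. Thus $1\le e\le\dim G$. We fix $M$ such that
\begin{equation}\label{eq: maximality}
\text{no tuple of length $M$ in $\cF$ is $(e+1)$-free.}
\end{equation}

\begin{Lemma}\label{Lm: retraction}
For every $l$ there are an algebraically closed field $F$ with
$k\subseteq F\subset K$, a connected closed subgroup $H\subseteq G$ of dimension
$e$ defined over $F$, and elements $z_1,\dots,z_l\in G(F)$ normalizing $H$, such
that $\cF$ contains a generic point over $F$ of $z_1H\times\dots\times z_lH$.
\end{Lemma}

\begin{proof}
Put $l'=M(l+2)$ and take an $e$-free tuple in $\cF$ of length $M(l'+1)$. Read it
from left to right. {\em Freeze} an entry whenever its transcendence degree over
the field generated over $k$ by the previously frozen entries exceeds $e$. The
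frozen entries form an $(e+1)$-free tuple, so by \eqref{eq: maximality} there are
fewer than $M$ of them. Hence some $l'$ consecutive entries $y_1,\dots,y_{l'}$ are
all unfrozen.

Let $F$ be the algebraic closure in $K$ of the field generated over $k$ by the
entries frozen before them. Then $\td(y_j/F)\le e$ because $y_j$ was not frozen,
and $\td(y_j/F(y_1,\dots,y_{j-1}))\ge e$ because the original tuple was $e$-free.
So $(y_1,\dots,y_{l'})$ is a generic point over $F$ of a product
$Z_1\times\dots\times Z_{l'}$ of irreducible closed subsets of $G$, each of
dimension $e$.

Cut the indices into $M$ consecutive intervals of length $l+2$. Suppose that each
interval contains a pair $i<j$ with $\dim\overline{Z_iZ_j}>e$. The $M$
corresponding products $y_iy_j$ form a tuple in $\cF$. They are independent over
$F$, and each has transcendence degree greater than $e$. This contradicts
\eqref{eq: maximality}.

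Hence there is an interval, which we renumber as $0,1,\dots,l+1$, in which
$\dim\overline{Z_iZ_j}=e$ for all $i<j$. By Lemma \ref{Lm: cosets},
$$Z_i^{-1}Z_i=Z_jZ_j^{-1}\qquad(0\le i<j\le l+1).$$
Put $H=Z_0^{-1}Z_0=Z_{l+1}Z_{l+1}^{-1}$. Let $1\le i\le l$ and $z_i\in Z_i(F)$.
Comparing $Z_i$ with the left end $Z_0$ gives $Z_i=Hz_i$. Comparing it with the
right end $Z_{l+1}$ gives $Z_i=z_iH$. So $z_i$ normalizes $H$, and
$(y_1,\dots,y_l)$ is the required point.
\end{proof}

\subsection{The two ends}

\begin{Lemma}\label{Lm: two ends}
We have $e=\dim G$.
\end{Lemma}

\begin{proof}
Suppose that $e<\dim G$, and apply Lemma \ref{Lm: retraction} with
$l=3(2M+\dim G)+2$. The Lie algebra of $H$ is a non-zero proper subspace of
$\g\otimes K$. By Lemma \ref{Lm: moving}, there are $b\in G(K)$ and an interval
$[p,q]$ of length at least $2M+\dim G$ such that
$$(b,y_p,\dots,y_q)\in\cF,\qquad bHb^{-1}\ne H.$$

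Adjoining $b$ to $F$ lowers the transcendence degree of $(y_p,\dots,y_q)$ by at
most $\dim G$. So all but at most $\dim G$ of the $y_j$ have transcendence degree
$e$ over $F(b,y_p,\dots,y_{j-1})$. Keep $2M$ of these and delete the others. We
obtain
$$(b,u_1,\dots,u_M,v_1,\dots,v_M)\in\cF,$$
where $(u_1,\dots,v_M)$ is a generic point over $F(b)$ of a product of $2M$ cosets
of $H$, all lying in the normalizer of $H$.

Put $u_j'=bu_jb^{-1}$. Moving $b$ past the $u_j$ by \eqref{eq: block move} and
then deleting it gives
$$(u_1',\dots,u_M',v_1,\dots,v_M)\in\cF.$$
Now use the move $(x,y)\mapsto(y,y^{-1}xy)$ to carry $u_M',u_{M-1}',\dots,u_2'$,
in this order, to the right, until each $u_j'$ stands just before $v_j$. On the
way $u_j'$ is replaced by $p_j^{-1}u_j'p_j$, where $p_j=v_1\cdots v_{j-1}$ and
$p_1=1$. Fusing each of the $M$ adjacent pairs gives
$$(f_1,\dots,f_M)\in\cF,\qquad f_j=(p_j^{-1}u_j'p_j)\cdot v_j.$$

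Let $F_j$ be the algebraic closure of $F(b,u_1,v_1,\dots,u_{j-1},v_{j-1})$. The
points $p_j$ and $f_1,\dots,f_{j-1}$ are defined over $F_j$. The pair
$(p_j^{-1}u_j'p_j,\,v_j)$ is a generic point over $F_j$ of a product $X\times Y$,
where $X$ and $Y$ are cosets with
$$X^{-1}X=p_j^{-1}bHb^{-1}p_j,\qquad YY^{-1}=H.$$
These two groups are different, because $p_j$ normalizes $H$ and $b$ does not. By
Lemma \ref{Lm: cosets}, $\dim\overline{XY}>e$, that is, $\td(f_j/F_j)\ge e+1$.
Thus $(f_1,\dots,f_M)$ is $(e+1)$-free, which contradicts \eqref{eq: maximality}.
\end{proof}

\begin{proof}[Proof of Theorem D]
Let $h$ be the order of $G/G^0$. By Lemma \ref{Lm: two ends}, the family $\cF$
contains a $(\dim G)$-free tuple of length $mh$. It is a generic point over $k$ of
a product of connected components of $G$. Cut it into $m$ segments of length $h$.
In each segment two of the $h+1$ initial products agree modulo $G^0$, so the
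product of some consecutive entries lies in $G^0$. Fuse these entries and delete
the rest.

The result is a tuple in $\cF$ which is a generic point of $(G^0)^m$ over $k$. In
particular it does not lie in $W$. Hence, for almost all $\nu$, some fan in
$\Sigma_\nu$ is mapped into $(G^0)^m\setminus W$. This contradicts $(ii)$.
\end{proof}

\section{Finite orbits and simple loops}\label{sec: applications}

Here we prove Theorems C, A and B, in this order.

\subsection{Representations into a basic group}
For a homomorphism to a basic group $G\subseteq\Aut\g$, condition (U) refers to
the eigenvalues on $\g$, and in condition (T) we allow conjugation by any element
of $\Aut\g$.

\begin{Proposition}\label{Prp: basic}
For every basic group $G$ there is a number $N_G$ with the following property. If
$\rho\colon\pi\to G$ has Zariski dense image and satisfies {\rm(U)} or {\rm(T)},
then every fan of length $N_G$ has an entry in $\Ker\rho$.
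\end{Proposition}

\begin{proof}
Let $\mathcal O$ and $\cT$ be the sets of Lemmas \ref{Lm: basic}$(c)$ and
\ref{Lm: torsion}. Let $W\subset(G^0)^6$ consist of the tuples
$(x_1,x_1',x_2,x_2',x_3,x_3')$ for which either some $(x_i,x_i')$ lies outside
$\mathcal O$ or
$$(x_1x_1',\ x_2x_2',\ x_3x_3')\in\overline{\cT}.$$
This is a proper closed subset. Put $N_G=N(G,W)$.

Suppose that the conclusion fails for $\rho$. By Theorem D there is a fan
$(X_1,X_2,X_3)$, written as three segments of length two, whose image lies in
$(G^0)^6\setminus W$. Let $\eta_i$ be the product of the two entries of $X_i$, and
put $\eta=(\eta_1,\eta_2,\eta_3)$. Then $\rho(\eta)\notin\cT$, so
$\rho(c_j(\eta))$ is not quasi-unipotent for some $j\ge1$.

Apply the move \eqref{eq: block move} to the first two segments $2j$ times. We get
a fan $(X_1',X_2',X_3)$ in which $X_i'$ is conjugate to $X_i$ and has product
$(\eta_1\eta_2)^j\eta_i(\eta_1\eta_2)^{-j}$. By \eqref{eq: cj}, the product of the
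last four entries of this fan is $c=c_j(\eta)$. So $c$ is a simple loop, and (U)
fails.

Now assume (T). Consider the disc with six holes that carries the new fan, and let
$T$ be the Dehn twist about a curve surrounding the last four holes. It fixes the
entries of $X_1'$ and conjugates those of $X_2'$ and $X_3$ by $c^{\pm1}$. By (T),
$\rho\circ T^l=\alpha\rho\alpha^{-1}$ for some $l\ge1$ and $\alpha\in\Aut\g$. The
pairs $\rho(X_1')$ and $\rho(X_3)$ have trivial centralizers in $\Aut\g$. Since
$\alpha$ centralizes the first of them, $\alpha=1$. Then $\rho(c)^l$ centralizes
the second, so $\rho(c)^l=1$. Thus $\rho(c)$ is quasi-unipotent, a contradiction.
\end{proof}

We now fix the constant of the main theorems. Let $N_0(r)$ be a positive integer
which is at least $N_G$ for each of the finitely many basic groups of dimension at
most $r^2$, and put
$$N(r)=\max\bigl\{r^2N_0(r),\ (r+1)J(r)^2\bigr\}.$$

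\subsection{Boundary loops}

\begin{proof}[Proof of Theorem C]
The algebra $\g_\rho$ is the direct sum of its minimal non-zero $\pi$-invariant
ideals, and there are at most $r^2$ of these. Let $\g$ be one of them, and let
$\bar\rho\colon\pi\to\Aut\g$ be the action of $\pi$ on it. The Zariski closure $G$
of $\bar\rho(\pi)$ is the image of $\mathbf G$. It is a basic group of dimension
at most $r^2$.

The homomorphism $\bar\rho$ inherits either condition from $\rho$. For (U) this
holds because homomorphisms of algebraic groups preserve Jordan decompositions.
For (T), suppose that $\rho\circ T^l=h\rho h^{-1}$ with $h\in\GL_r(\C)$. Then $h$
normalizes $\rho(\pi)$ and $\mathbf G$, so it acts on $\g_\rho$ and permutes the
minimal invariant ideals. Some power $h^t$, $t\ge1$, preserves $\g$, and it
conjugates $\bar\rho$ to $\bar\rho\circ T^{lt}$.

By Proposition \ref{Prp: basic}, every fan of length $N_0(r)$ has an entry in
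$\Ker\bar\rho$. Since the boundary loops form a fan, fewer than $N_0(r)$ of them
act non-trivially on $\g$. Summing over the ideals gives $(a)$. If $\g_\rho\ne0$,
then $\bar\rho$ is non-trivial and Lemma \ref{Lm: genus gives fan} gives
$g<N_0(r)$. This proves $(c)$.

Finally, let $\rho$ be strongly irreducible. Then $\mathbf G^0$ is irreducible, so
it is reductive and its center consists of scalars. Hence its commutator subgroup
is irreducible too, and its Lie algebra is $\g_\rho$. An element of $\mathbf G$
acting trivially on $\g_\rho$ commutes with this subgroup and is therefore scalar.
So $(b)$ follows from $(a)$.
\end{proof}

\subsection{Large genus}

\begin{proof}[Proof of Theorem A]
In both parts $\rho$ satisfies (U). By Theorem C$(c)$, the group
$\Gamma=\rho(\pi)$ is virtually solvable. By Jordan--Malcev--Platonov Theorem we
may assume that it has a normal subgroup $\Delta$ of index at most $J=J(r)$
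consisting of triangular matrices. The unipotent elements of $\Delta$ form a
normal subgroup $U$ of $\Gamma$, and $\Delta/U$ is abelian.

\step{Claim.} {\em There is a standard system with $\rho(a_1),\rho(b_1)\in U$.}

\smallskip
Since $g\ge(r+1)J^2$, the surface contains $r+1$ disjoint subsurfaces of genus
$J^2$, each with one boundary component. By Lemma \ref{Lm: trivial handle}$(a)$,
applied to $\Gamma/\Delta$, each of them contains a one-holed torus whose loops
are mapped into $\Delta$. Join these tori by bands to obtain a subsurface $S$ of
genus $r+1$ with one boundary component. As $\Delta$ is normal, all loops of $S$
are mapped into $\Delta$.

The diagonal entries define $r$ characters of $\pi_1(S)$. They have finite images
by (U), because $H_1(S;\Z)$ is generated by finitely many simple closed curves.
Applying Lemma \ref{Lm: trivial handle}$(b)$ to these characters in turn, we reach
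a one-holed torus on which all of them are trivial. Take it as the first handle of
a standard system. This proves the Claim.

\smallskip
$a)$ Apply Lemma \ref{Lm: slide} to $\pi\to\Gamma/U$. It shows that every element
of $\Gamma/U$ is the image of a simple loop. A quasi-unipotent element of $\Gamma$
has a positive power in $U$, so $\Gamma/U$ is a torsion group. It is also finitely
generated and virtually abelian, hence finite.

$b)$ The elements $\rho(a_1)$ and $\rho(b_1)$ are now both unipotent and of finite
order, so they are trivial. Lemma \ref{Lm: slide} then applies to $\rho$ itself
and shows that every element of $\Gamma$ has finite order. Hence $U=\{1\}$, and
$\Gamma$ is finite by $(a)$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let a connection of rank $r$ on a generic curve of genus $g\ge N(r)$ have
vanishing $p$-curvature for almost all $p$. By Shankar Theorem its monodromy has
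finite order on every simple loop. By Theorem A$(b)$ the monodromy group is
finite.
\end{proof}

\begin{Remark}
Shankar Theorem and Theorem C$(b)$ also give information in small genus. Consider
a connection of rank $r\ge2$ on a generic curve of any genus, with strongly
irreducible monodromy and at least $N(r)$ non-scalar local monodromies. Then its
$p$-curvature cannot vanish for almost all $p$. This is what the conjecture
predicts, since such a monodromy group is infinite.
\end{Remark}

\begin{thebibliography}{BGMW}

\bibitem[BGMW]{BGMW} I.~Biswas, S.~Gupta, M.~Mj and J.~P.~Whang,
{\em Surface group representations in $\SL_2(\C)$ with finite mapping class
orbits}, Geom. Topol. {\bf 26} (2022), 679--719.

\bibitem[BGT]{BGT} E.~Breuillard, B.~Green and T.~Tao,
{\em Approximate subgroups of linear groups}, Geom. Funct. Anal. {\bf 21} (2011),
774--819.

\bibitem[BM]{BM} S.~Bronstein and A.~Maret,
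{\em Tykhyy's conjecture on finite mapping class group orbits}, arXiv:2409.04379.

\bibitem[CDM]{CDM} S.~Cantat, C.~Dupont and F.~Martin-Baillon,
{\em Rigidity of the dynamics of $\Aut(F_n)$ on representations into a compact
group}, arXiv:2603.09456.

\bibitem[DM]{DM} B.~Dubrovin and M.~Mazzocco,
{\em Monodromy of certain Painlev\'e-VI transcendents and reflection groups},
Invent. Math. {\bf 141} (2000), 55--147.

\bibitem[DT]{DT} N.~M.~Dunfield and W.~P.~Thurston,
{\em Finite covers of random $3$-manifolds}, Invent. Math. {\bf 166} (2006),
457--521.

\bibitem[FM]{FM} B.~Farb and D.~Margalit,
{\em A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[Hr]{Hr} E.~Hrushovski,
{\em Stable group theory and approximate subgroups}, J. Amer. Math. Soc. {\bf 25}
(2012), 189--243.

\bibitem[Ka]{Ka} N.~M.~Katz,
{\em Algebraic solutions of differential equations ($p$-curvature and the Hodge
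filtration)}, Invent. Math. {\bf 18} (1972), 1--118.

\bibitem[KS]{KS} T.~Koberda and R.~Santharoubane,
{\em Quotients of surface groups and homology of finite covers via quantum
representations}, Invent. Math. {\bf 206} (2016), 269--292.

\bibitem[Ku]{Ku} M.~Kuranishi,
{\em On everywhere dense imbedding of free groups in Lie groups}, Nagoya Math. J.
{\bf 2} (1951), 63--71.

\bibitem[LLL]{LLL} Y.~H.~J.~Lam, A.~Landesman and D.~Litt,
{\em Finite braid group orbits on $\SL_2$-character varieties}, arXiv:2308.01376.

\bibitem[LL]{LL} A.~Landesman and D.~Litt,
{\em Canonical representations of surface groups}, Ann. of Math. (2) {\bf 199}
(2024), 823--897.

\bibitem[La]{La} M.~Laurent,
{\em \'Equations diophantiennes exponentielles}, Invent. Math. {\bf 78} (1984),
299--327.

\bibitem[Lin]{Lin} V.~Lin, {\em Braids and permutations}, arXiv:math/0404528.

\bibitem[LT]{LT} O.~Lisovyy and Yu.~Tykhyy,
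{\em Algebraic solutions of the sixth Painlev\'e equation}, J. Geom. Phys.
{\bf 85} (2014), 124--163.

\bibitem[Lit]{Litt} D.~Litt,
{\em Motives, mapping class groups, and monodromy}, arXiv:2409.02234.

\bibitem[MP]{MP} J.~Malestein and A.~Putman,
{\em Simple closed curves, finite covers of surfaces, and power subgroups of
$\operatorname{Out}(F_n)$}, Duke Math. J. {\bf 168} (2019), 2701--2726.

\bibitem[PSW]{PSW} A.~Patel, A.~N.~Shankar and J.~P.~Whang,
{\em The rank two $p$-curvature conjecture on generic curves}, Adv. Math.
{\bf 386} (2021), 107800.

\bibitem[Sh]{Sh} A.~N.~Shankar,
{\em The $p$-curvature conjecture and monodromy around simple closed loops},
Duke Math. J. {\bf 167} (2018), 1951--1980.

\bibitem[We]{We} B.~A.~F.~Wehrfritz, {\em Infinite linear groups}, Springer, 1973.

\end{thebibliography}

\end{document}
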